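\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}

\title{\bfseries Nonexistence of the zero-diffusion limit\\ for smooth electron sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-dimensional Vlasov--Poisson system for a plasma, on the line or on a circle with a neutralizing background, with data carried by the graph of a smooth velocity field. These electron sheets were proposed by Majda, Majda, and Zheng as a model for vortex sheets, with Fokker--Planck diffusion in the role of viscosity. We prove that vanishing diffusion does not select a solution. For every sequence of diffusion coefficients tending to zero, there is a fixed $C^\infty$ sheet whose regularized solutions converge, along two subsequences, to two different weak solutions. The same holds for vanishing temperature and for every combination of the two limits. The two solutions are free of point charges at almost every time, and they separate immediately after a first singularity at which the density is still integrable. In particular, excluding persistent point charges does not restore uniqueness.
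\end{abstract}

\section{Introduction}

The Vlasov--Poisson system describes a collisionless plasma moving in its own electric field. When the plasma is cold and one-dimensional, its distribution function is carried by a curve in the phase plane, called an \emph{electron sheet}. While this curve is a graph, the system reduces to the pressureless Euler--Poisson equations, whose smooth solutions break down if the initial compression reaches a threshold \cite{Dawson,ELT}. After this wave breaking the sheet may fold, and the motion has to be continued as a measure solution of the kinetic equation.

We ask whether a small amount of diffusion or of temperature determines this continuation. Consider
\begin{equation}\label{VP}
\begin{cases}
\partial_tf+v\,\partial_xf+E\,\partial_vf=\nu\,\partial_v^2f,\qquad E=G*\rho,\qquad \rho=\int f\,dv,\\[1mm]
f|_{t=0}=\rho_0(x)\,\mathcal M_\theta\big(v-u_0(x)\big),
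\end{cases}
\end{equation}
for $x\in\Omega$ and $v\in\R$. Here $\nu,\theta\ge0$, $\rho_0$ is a probability density, and $\mathcal M_\theta$ is the centered Gaussian of variance $\theta$, with $\mathcal M_0=\delta_0$. We fix a background density $b\ge0$ and take $\Omega=\R$ if $b=0$ and $\Omega=\R/b^{-1}\mathbb Z$ if $b>0$. The kernel $G$ is the odd function on $\Omega$ with $G(z)=\frac12-bz$ for $0<z<1/b$, so that $\partial_xE=\rho-b$. The electron sheet problem is the case $\theta=\nu=0$. For smooth data and $(\theta,\nu)\ne(0,0)$, there is a unique solution $f^{\theta,\nu}$ with bounded density $\rho$.

Zheng and Majda \cite{ZM} proved the existence of global weak solutions with measure data. Majda, Majda, and Zheng \cite{MMZ} developed the problem as a simpler analogue of the vortex sheet problem, for which vanishing viscosity has been conjectured to be the correct selection principle, see \cite{GMajda}. They found explicit nonunique solutions, which rest on the concentration of charge. Their computations indicated that the zero-diffusion limit converges to one of these solutions and that a particle method converges to another. Wei \cite{Wei} constructed solutions in which concentrations disappear as soon as they form, and Zhang, Zheng, and Mauser \cite{ZZM} obtained weak solutions as subsequential semiclassical limits. Uniqueness holds as long as one solution has bounded density \cite{Hauray}, a property that is lost at wave breaking. To our knowledge, two questions have remained open. Does the zero-diffusion limit exist for every smooth sheet? Is the solution unique once persistent point charges are excluded?

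Recent results on nonuniqueness concern other settings. Iacobelli \cite{Iacobelli} treats the one-dimensional equation with a source and a singular ion background. Huang, Wu, and Xiong \cite{HWX} treat the three-dimensional system, for bounded data with a designed tail at large velocities. In both works uniqueness fails from the initial time, and the theorems do not concern the behavior of a regularization. Failure of selection by vanishing diffusion is known for linear transport by prescribed rough velocity fields \cite{CCS,HT,GGS}. In \eqref{VP} the field cannot be prescribed, and all its roughness must be produced by the smooth datum.

We answer both questions in the negative. We call a solution with $\theta=\nu=0$ \emph{admissible} if it is a superposition of solutions of $\ddot x=E(x,t)$ and its density has no atoms for almost every $t$, see Definition~\ref{admissible}. Its field is then continuous in $x$ for almost every $t$, and \eqref{VP} holds in distributions with no convention needed for the product $Ef$.

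\begin{theorem}[Main theorem]\label{main}
Let $b\ge0$. There are a time $T_*>0$ and a nonempty compact set $\mathcal D\subset C_c^\infty(\Omega)^2$ of data $(\rho_0,u_0)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every datum in $\mathcal D$, the admissible solution is unique on $[0,T_*]$. It is a smooth graph for $t<T_*$, and its density at time $T_*$ is integrable and smooth except at one point.
\item Every datum in $\mathcal D$ has two admissible solutions on $[0,2T_*]$ whose densities differ at a sequence of times decreasing to $T_*$.
\item Let $(\theta_j,\nu_j)\ne(0,0)$ be any sequence of nonnegative pairs tending to $(0,0)$. For every datum in a dense $G_\delta$ subset of $\mathcal D$, two subsequences of $f^{\theta_j,\nu_j}$ converge narrowly, at every time in $[0,2T_*]$, to two admissible solutions as in (ii).
\end{enumerate}
\end{theorem}

The choice $\theta_j=0$ is the zero-diffusion limit with a fixed initial sheet. The choice $\nu_j=0$ is the cold limit of classical solutions of the Vlasov--Poisson system. Our data are infinitely degenerate at the point where the singularity forms, and genericity in (iii) is relative to $\mathcal D$. We make no claim about analytic data, the attractive sign, or the semiclassical limit.

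The proof rests on three results.

The first is an ordering principle, Lemma~\ref{order}. Since the force is repulsive, particles that pass through a portion of the sheet can only push its points apart. A portion that would not fold by itself therefore never folds. We work in mass coordinates, as is customary for sticky particles \cite{BGSW,DMN}, and use the coordinates that keep their order as barriers.

The second is an alternation theorem, Theorem~\ref{switch}. The datum contains thin zones $Z_1,Z_2,\dots$ that would break at times decreasing to $T_*$. A zone that breaks emits a small bunch of particles, which the rest of the sheet accelerates. If $Z_{n+1}$ breaks, its bunch crosses $Z_n$ and prevents it from breaking. If $Z_{n+1}$ is prevented from breaking, then $Z_n$ breaks. Since there is no earliest zone, both parities are possible. An accumulation of events with no first one also underlies Ballard's example of nonuniqueness for impacts under a smooth force \cite{Ballard}. Transfer of information through infinitely many scales is used in \cite{HWX}, and alternation between scales in \cite{CCS,HT}.

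The third is a locality property of the regularized problem, Proposition~\ref{locality}. We do not compute what the earliest zones emit in the presence of noise. We only show that, in the limit, the emitted mass does not depend on the later zones. These can then be chosen so as to turn that mass into either parity, and Baire's theorem concludes the proof.

Section~\ref{prelim} contains the Lagrangian formulation and the ordering principle. The data are constructed in Section~\ref{data}, and the alternation theorem is proved in Section~\ref{alternation}. Section~\ref{selection} proves locality and Theorem~\ref{main}.

\section{Preliminaries}\label{prelim}

In this section we rewrite \eqref{VP} as an equation for a random path with a monotone force. The letters $c,C$ denote positive absolute constants, and $U\asymp V$ means that $U$ lies between $cV$ and $CV$.

\subsection{Mass coordinates and removal of the background}

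The scaling $(x,t)\mapsto(\kappa^2x,\kappa t)$ changes $(b,\theta,\nu)$ into $(b/\kappa^2,\kappa^2\theta,\kappa\nu)$. We may thus assume that $b\le1/2$ and that $b$ is smaller than any given absolute constant. Put $\omega=\sqrt b$ and $T_*=\omega^{-1}\arctan\omega$. From now on, $(\xi,\tau)$ denote the position and the time of \eqref{VP}, with the origin of time moved to $T_*$. We use the classical lens transformation \cite{Niederer}, with
$$
t=\frac{\tan\omega\tau}{\omega}\in[-1,1],\qquad \chi(t)=\cos\omega\tau=(1+bt^2)^{-1/2},\qquad g=\chi^3\in[\tfrac12,1].
$$
For $b=0$ this means $T_*=1$, $t=\tau$, and $\chi=g=1$. A dot denotes $d/dt$. The mass coordinate $\alpha\in I=(-\frac12,\frac12)$ is called the \emph{label}, and a datum is described by a function $J$ of the following kind.

\begin{assumption}\label{H}
$J\in C^\infty(I\times[-1,1])$ and $\partial_t^2J=g$. At $t=-1$ we have $J\ge1/C_0$, $|\partial_tJ|\le C_0$, and $\int_IJ\,d\alpha\le C_0$, where $C_0$ is an absolute constant.
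\end{assumption}

Put $X(\alpha,t)=\int_0^\alpha J(\beta,t)\,d\beta$. Then $\partial_t^2X=g\alpha$, and $\bar x(t)=\int_IX\,d\alpha$ is affine. The change of position is
\begin{equation}\label{lens}
\xi=\chi(t)\,\big(x-\bar x(t)\big).
\end{equation}
The sheet $(\rho_0,u_0)$ described by $J$ is the initial law of $(\xi,d\xi/d\tau)$ for $x=X(\alpha,t)$, with $\alpha$ uniformly distributed in $I$.

Let $\zeta$ be a standard Gaussian variable and $B$ a Brownian motion starting at time $-1$, with $\alpha,\zeta,B$ independent. Put $W(t)=\chi(-1)\sqrt\theta\,\zeta+\sqrt{2\nu}\int_{-1}^t\chi^2\,dB$, and consider
\begin{equation}\label{MV}
\begin{aligned}
&x(-1)=X(\alpha,-1),\qquad \dot x(t)=\partial_tX(\alpha,-1)+\int_{-1}^tg(r)F(x(r),r)\,dr+W(t),\\
&F(z,t)=\EE\,G\big(\chi(t)(z-x(t))\big)+b\chi(t)\big(z-\bar x(t)\big).
\end{aligned}
\end{equation}
Since $d\tau=\chi^2dt$, \eqref{lens} gives $d(d\xi/d\tau)=-b\xi\,d\tau+\chi^{-1}d\dot x$. Moreover, $F=E+b\xi$. Hence \eqref{MV} is the stochastic characteristic system of \eqref{VP}. A solution of \eqref{VP} with bounded $\rho$ has a Lipschitz field and is the law of its characteristics, so the two problems are equivalent. Since $G(z)+bz$ is a nondecreasing step function, $F$ is nondecreasing in $z$.

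\begin{lemma}[The regularized problem]\label{regularized}
Let $\eps=\sqrt{\theta+\nu}\in(0,1]$. Then \eqref{MV} has a unique solution with $F$ Lipschitz in $z$. The Lipschitz constant of $F$ and the density of $x(t)$ are at most $L=C/\eps$, and $|x|+|\dot x|\le C(1+\|W\|_\infty)$. The law of $x$ in $C^1([-1,1])$ depends continuously on $(X,\partial_tX)(\cdot,-1)$ in the uniform norm.
\end{lemma}

\begin{proof}
Let $F$ be any Borel function that is nondecreasing and uniformly Lipschitz in $z$, with $|F-b\chi(z-\bar x)|\le\frac12$. Solve the first line of \eqref{MV}, and let $\hat F$ be given by the second. Gronwall's lemma gives the bound on $|x|+|\dot x|$. The derivative $\partial_z\hat F$ is the density of $x(t)$, periodized with period $1/(b\chi)$ if $b>0$.

Write $B(t)=(t+1)\zeta'/\sqrt2+B^\circ(t)$, where the bridge $B^\circ$ is independent of the standard Gaussian $\zeta'$. Vary one of $\alpha,\zeta,\zeta'$ and keep everything else fixed. As long as two paths are ordered, the force pushes them apart. Hence, for $t+1\le1/(2C_0^2)$, $x(t)$ increases in $\alpha$ with slope at least $1/(2C_0)$. At later times it increases in $\zeta$ and $\zeta'$ with slopes at least $c\sqrt\theta$ and $c\sqrt\nu$. Also $|F(z,t)-F(z',t)|\le1+b|z-z'|$, so $x(t)$ moves by at most $C<1/b$ when the variable runs through an interval of length one. Summing over such intervals gives $\partial_z\hat F\le L$, whatever the Lipschitz constant of $F$.

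For two such fields that are $L$-Lipschitz, the monotonicity of $G(z)+bz$ gives
$$
\|(\hat F_1-\hat F_2)(\cdot,t)\|_\infty\le(L+1)\operatorname{ess\,sup}|x_1(t)-x_2(t)|\le C_L\int_{-1}^t\|(F_1-F_2)(\cdot,r)\|_\infty\,dr.
$$
Picard iteration and Gronwall's lemma give existence, uniqueness, and continuous dependence.
\end{proof}

For any law $\PP$ on paths, let $\rho_t$ be the law of $x(t)$ and put
$$
M(z,t)=\frac12\int\sgn(z-z')\,\rho_t(dz').
$$
Let $\mathcal G=\{\|W\|_\infty\le\sqrt\eps\}$, so that $\PP(\mathcal G^c)\le Ce^{-c/\eps}$. On $\mathcal G$ the solution of \eqref{MV} satisfies $|x|+|\dot x|\le R$ for an absolute constant $R$, and we assume $2Rb<1$. Since $G$ is odd, $\EE x-\bar x$ solves a homogeneous linear equation with zero data and vanishes. As $G(z)+bz=\frac12\sgn z$ for $|z|<1/b$, we obtain
\begin{equation}\label{FM}
|F(z,t)-M(z,t)|\le Ce^{-c/\eps}\qquad\text{for }|z|\le R.
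\end{equation}

\subsection{Admissible solutions}

Without noise, $F=M$ on $[-R,R]$. In the new variables, the notion of solution given in the introduction therefore reads as follows.

\begin{definition}[Admissible solution]\label{admissible}
A probability measure $\PP$ on $C^1([-1,1])$ is an admissible solution with datum $J$ if
\begin{enumerate}[label=(\alph*)]
\item $(x,\dot x)(-1)$ has the law of $(X,\partial_tX)(\alpha,-1)$,
\item $\rho_t$ has no atoms for almost every $t$,
\item almost every path satisfies $\ddot x=gM(x,t)$ in integral form.
\end{enumerate}
\end{definition}

Of three distinct points, one lies between the other two. Hence, if $\rho_t$ has no atoms, every Borel set $\mathcal A$ of paths satisfies
\begin{equation}\label{triple}
\iint_{\mathcal A\times\mathcal A}\big|M(x(t),t)-M(x'(t),t)\big|\,d\PP(x)\,d\PP(x')\ge\tfrac13\,\PP(\mathcal A)^3.
\end{equation}

\begin{lemma}[Compactness]\label{compactness}
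Let $\PP^j$ be the laws of solutions of \eqref{MV} with $\eps_j\to0$, whose data $(X^j,\partial_tX^j)(\cdot,-1)$ converge uniformly to those of $J$. Then a subsequence converges narrowly to an admissible solution with datum $J$.
\end{lemma}

\begin{proof}
Since $W\to0$ uniformly, the bound of Lemma~\ref{regularized} gives tightness in $C^1$. Let $\PP$ be a limit. It clearly satisfies (a).

Let $z$ be the difference of two independent solutions of \eqref{MV}. Apply It\^o's formula to $\tanh(z/r)\,\eta\tanh(\dot z/\eta)$. The term coming from the derivative in $z$ is nonnegative, and the second order term is $O(\nu/\eta)$. The increments of $F$ dominate those of $M$. Letting $r\to0$, we find
$$
\int_{-1}^1\EE\big[\,|M(x,t)-M(x',t)|\,\mathbf 1_{\{|\dot z|\le\eta\}}\big]\,dt\le C(\eta+\nu/\eta).
$$
By \eqref{triple}, $\int_{-1}^1\sup_v\PP^j(|\dot x(t)-v|<\eta/2)^3\,dt\le C(\eta+\nu_j/\eta)$. The integrand is lower semicontinuous in the law. Letting $j\to\infty$ and then $\eta\to0$, we see that under $\PP$ the law of $\dot x(t)$ has no atoms for almost every $t$. For two $C^1$ paths, the set $\{t:x=x',\ \dot x\ne\dot x'\}$ is countable, so (b) follows from Fubini's theorem.

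At each time at which $\rho_t$ has no atoms, \eqref{FM} gives $F^j(\cdot,t)\to M(\cdot,t)$ uniformly on $[-R,R]$. We can thus pass to the limit in \eqref{MV}, which gives (c).
\end{proof}

Let $\PP$ be admissible. We call the elements $x_p$ of its support \emph{particles}. The support is compact, and every particle satisfies (c), because $M(\cdot,t)$ is continuous for almost every $t$. The label $\alpha_p$ is defined by $x_p(-1)=X(\alpha_p,-1)$. It is uniformly distributed, and every label is carried by at least one particle. We discard the labels $\pm\frac12$. For almost every $t$ with $x_p(t)<x_q(t)$,
\begin{equation}\label{between}
\ddot x_q-\ddot x_p=g\,\rho_t\big((x_p,x_q)\big)\ge0.
\end{equation}
In particular, $|x_q-x_p|$ is a convex function of time.

\begin{lemma}[Ordering principle]\label{order}
Let $\mathcal I\subset I$ be an interval. Let $\tilde J$ be smooth on $\mathcal I\times[t',t'']$, with $\partial_t^2\tilde J=g$, $\inf\tilde J>0$, and $\partial_t\tilde J$ bounded. For particles with labels $\alpha_p<\alpha_q$ in $\mathcal I$, put $z=x_q-x_p$ and $\bar z=\int_{\alpha_p}^{\alpha_q}\tilde J\,d\alpha$. If $z\ge\bar z$ and $\dot z\ge\dot{\bar z}$ for all such pairs at time $t'$, then the same holds on $[t',t'']$.
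\end{lemma}

\begin{proof}
Choose $d>0$ such that $\tilde J+r\,\partial_t\tilde J>0$ for $0\le r\le d$. For these $r$, convexity gives $z(t'+r)\ge\bar z(t')+r\dot{\bar z}(t')>0$ as long as $z$ is positive. Thus all particles with labels in $\mathcal I$ remain ordered up to time $t'+d$. On this interval \eqref{between} gives $\ddot z\ge g(\alpha_q-\alpha_p)=\ddot{\bar z}$. The inequalities therefore persist, and the argument can be repeated with the same $d$.
\end{proof}

\section{The initial data}\label{data}

We first construct a sheet in which each small positive label comes close to breaking at its own time. We then insert the zones that do break.

\subsection{Construction}

Let $K(t,r)=\int_r^t(t-r')g(r')\,dr'$, so that $\partial_t^2K=g$ and $\frac14(t-r)^2\le K\le\frac12(t-r)^2$. Put
$$
J_0(\alpha,t)=K\big(t,T(\alpha)\big)+h(\alpha),
$$
where $T:I\to[-1,1]$ and $h$ are fixed smooth functions with $h(\alpha)>0$ for $\alpha\ne0$. For $|\alpha|\le\frac14$ we take
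$$
T(\alpha)=e^{-1/\alpha}\ \ (\alpha>0),\qquad T(\alpha)=0\ \ (\alpha\le0),\qquad h(\alpha)=e^{-3/|\alpha|}.
$$
Near $\pm\frac12$ we take $T=-1$, and $h$ equal to the derivative of the quantile function, at level $\alpha+\frac12$, of a $C_c^\infty$ probability density that is positive exactly on an open interval. The inverse of $T$ on $(0,\frac14]$ is
$$
m(r)=\frac1{\log(1/r)},\qquad\text{with}\qquad r\,m'(r)=m(r)^2.
$$

Let $A$ be a large absolute constant. Let $\mathcal K$ be the set of sequences $\ba=(a_n)_{n\ge1}$ with $a_1=A$ and $\frac32\le a_{n+1}/a_n\le\frac74$. It is a compact metrizable space in the product topology. Put
$$
\ell_n=e^{-a_n},\qquad s_n=e^{-a_n^4},\qquad \alpha_n=m(s_n)=a_n^{-4},\qquad \lambda_n=a_n^{-8},\qquad k_n=\ell_n\lambda_n^{-9}.
$$
Then
\begin{equation}\label{scales}
\ell_n^{7/4}\le\ell_{n+1}\le\ell_n^{3/2},\qquad s_n^{10}\le s_{n+1}\le s_n^5,\qquad \alpha_{n+1}\le\frac{\alpha_n}5,\qquad \sum_{j\ge n}\ell_j\le2\ell_n.
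\end{equation}
We take $A$ so large that $\lambda_n$ is small, $\ell_n$ is small compared with each power of $\lambda_n$ used below, and $s_n$ is small compared with each power of $\ell_n$ used below.

The \emph{zones} are the disjoint intervals $Z_n=(\alpha_n-\ell_n,\alpha_n)$. A label is \emph{regular} if it is positive and belongs to no zone. Since $T'\le s_n/\lambda_n$ on $Z_n$,
\begin{equation}\label{Tzone}
0\le s_n-T\le s_n\ell_n/\lambda_n\qquad\text{on }\overline{Z_n}.
\end{equation}
Fix $\varphi\in C_c^\infty(0,1)$ that is nondecreasing on $(0,\frac13]$, equal to $1$ on $[\frac13,\frac23]$, and nonincreasing on $[\frac23,1)$. Put $\psi_n(\alpha)=s_nk_n\ell_n\,\varphi\big((\alpha-\alpha_n+\ell_n)/\ell_n\big)$. The datum associated with $\ba$ is
$$
J=\begin{cases}
J_0+(t-T)\,\psi_n'+(\psi_n')^2&\text{on the left half of }Z_n,\\
J_0+(t-s_n)\,\psi_n'&\text{on the right half of }Z_n,\\
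J_0&\text{outside the zones}.
\end{cases}
$$
Thus the labels in $Z_n$ receive the additional velocity $\psi_n\ge0$.

\begin{lemma}\label{Jprop}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item $J$ satisfies Assumption~\ref{H}, and $\ba\mapsto(\rho_0,u_0)$ is a homeomorphism of $\mathcal K$ onto a compact set $\mathcal D\subset C_c^\infty(\Omega)^2$.
\item $J>0$ outside the point $(0,0)$ and the sets $Z_n\times(s_n,1]$. For $\alpha\in\overline{Z_n}$ we have $J\ge-Cs_n^2k_n^2$ at all times, and $J\ge c\lambda_n^4s_n^2$ for $t\le(1-\lambda_n^2)s_n$.
\item $\int_{Z_n}(J-J_0)\,d\alpha$ does not depend on $t$ and lies in $[0,\ell_ns_n^2/4]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The $C^r$ norm of the modification on $Z_n$ is at most $C_rs_n\ell_n^{-r}$, which is summable uniformly in $\ba$. Hence $J-J_0$ is smooth and depends continuously on $\ba$ in every $C^r$, and Assumption~\ref{H} holds with $C_0$ independent of $A$ and $b$. At $t=-1$ and near $\alpha=\pm\frac12$ we have $J=h$ and $\partial_tJ=0$. So $\rho_0\in C_c^\infty$, and $u_0$ is affine near both ends of the support of $\rho_0$. We extend $u_0$ affinely and multiply it by a fixed cutoff. The map is injective because the datum determines $J$, and hence the zones.

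(ii) On the left half of $Z_n$, $J\ge(\frac12(t-T)+\psi_n')^2+h$. On the right half $\psi_n'\le0$, so $J\ge J_0$ for $t\le s_n$, while $J\ge\frac14(t-s_n)^2+(t-s_n)\psi_n'\ge-(\psi_n')^2$ for $t\ge s_n$. The claims follow from $|\psi_n'|\le Cs_nk_n$ and \eqref{Tzone}.

(iii) The time derivative is $\int\psi_n'=0$. At $t=s_n$ the integrand lies in $[0,Cs_n^2k_n^2]$.
\end{proof}

\subsection{Labels that keep their order}

The next lemma shows that a particle with a nonzero label can pass a larger positive label only if it comes from a zone.

\begin{lemma}\label{regular}
Let $\PP$ be an admissible solution with datum $\ba\in\mathcal K$.
\begin{enumerate}[label=(\roman*)]
\item Every particle satisfies $x_p=X(\alpha_p,\cdot)$ on $[-1,0]$.
\item Let $\alpha_q>\max\{\alpha_p,0\}$. If $\alpha_p$ is regular or negative, then $x_p<x_q$ on $[-1,1]$. If $\alpha_p\in Z_n$, then $x_p<x_q$ on $[-1,s_n]$.
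\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{order} with $\mathcal I=I$, all particles are ordered for $t<0$. Hence $M(x_p,t)=\alpha_p$.

(ii) Lemma~\ref{order} applies with $\tilde J=J$ up to time $1$ on $[\alpha_1,\frac12)$ and on each interval $[\alpha_{n+1},\alpha_n-\ell_n]$. It applies up to time $s_n$ on $\overline{Z_n}$. If $\alpha_p=\alpha_n-\ell_n<\alpha_q\le\alpha_n$, it gives
$$
(\dot x_q-\dot x_p)(s_n)\ge\int_{\alpha_p}^{\alpha_q}\partial_tK(s_n,T)\,d\alpha+\psi_n(\alpha_q)\ge0,
$$
so $x_p<x_q$ at all later times by convexity. For $\alpha_p>0$ the claim follows by chaining these inequalities through the finitely many endpoints of zones between $\alpha_p$ and $\alpha_q$.

Let $\alpha_p<0$. As $\alpha_q\to0^+$, $(x_q-x_p)(0)$ has a positive limit, and $(\dot x_q-\dot x_p)(0)$ tends to $\int_{\alpha_p}^0\partial_tK(0,T)\,d\alpha$. This integral vanishes if $\alpha_p\ge-\frac14$. In that case convexity gives $x_p<x_q$ on $[0,1]$ for all small regular $\alpha_q$, and we chain again. Smaller labels $\alpha_p$ are covered by Lemma~\ref{order} on $(-\frac12,-\frac14]$.
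\end{proof}

Consequently, for almost every $t$ if $\alpha_p$ is regular, and for almost every $t\le s_n$ if $\alpha_p\in Z_n$,
\begin{equation}\label{defect}
M(x_p,t)=\alpha_p-\PP\{q:\ \alpha_q<\alpha_p,\ \alpha_q\text{ lies in a zone},\ x_q(t)>x_p(t)\}.
\end{equation}

\section{Alternation of the zones}\label{alternation}

In this section $\PP$ is an arbitrary admissible solution with datum $\ba\in\mathcal K$. At time $t$ the unperturbed sheet is most compressed near the label $m(t)$, and we measure positions from there. For $0\le r,t\le e^{-4}$, put
$$
P(t)=\int_0^tK(t,r')\,dm(r'),\qquad Y(r,t)=\int_t^rK(t,r')\,dm(r'),\qquad y_p=x_p-P.
$$
The functions $P$ and $Y$ do not depend on $\ba$. We have $\ddot P=gm$ and $\partial_t^2Y=g\,(m(r)-m(t))$, and $Y$ increases in $r$ and decreases in $t$.

We attach two numbers to $Z_n$, both evaluated at $t=\sqrt{s_n}$:
$$
\mu_n=\PP\big\{0<\alpha_p\le\alpha_n,\ y_p(t)\ge2\ell_n^{1/2}t^2\big\},\qquad
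\Lambda_n=\frac1{\ell_n}\Big(m(t)-\int_1^2M\big(P(t)-r\ell_n^{5/4}t^2,t\big)\,dr\Big).
$$
The first is the mass emitted by the zones $Z_j$ with $j\ge n$. The second depends on $\PP$ only through the density $\rho_t$. We say that $Z_n$ \emph{fires} if $\mu_n\ge\ell_n/3$ and $\Lambda_n\le2$. We say that it is \emph{quenched} if $\mu_n\le2\ell_{n+1}$ and $\Lambda_n\ge3$.

\begin{theorem}[Alternation]\label{switch}
If $\mu_{n+1}\ge\ell_n^{1.9}$, then $Z_n$ is quenched. If $\mu_{n+1}\le\ell_n^{2.1}$, then $Z_n$ fires. In particular, $Z_n$ is quenched if $Z_{n+1}$ fires, and $Z_n$ fires if $Z_{n+1}$ is quenched.
\end{theorem}

The last sentence follows from the first two, since $\ell_{n+1}/3\ge\ell_n^{7/4}/3\ge\ell_n^{1.9}$ and $2\ell_{n+2}\le2\ell_n^{9/4}\le\ell_n^{2.1}$.

For the rest of the section we fix $n$ and drop it from $\ell,s,\lambda,k,Z$. We also write
$$
\mu=\mu_{n+1},\qquad\tilde s=s_{n+1},\qquad\delta=\ell_{n+1}^{1/2}\in[\ell^{7/8},\ell^{3/4}],\qquad t_1=\tilde s^{3/4},\qquad t_2=\tilde s^{1/2}\le s^{5/2}.
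$$
Inequalities for accelerations are meant for almost every time.

\subsection{Repulsion from the point of compression}

On $[\tilde s/4,2\sqrt s]$ we have $r\,m'(r)\asymp\lambda$. For $r,t$ in this interval with $r/t\in[\frac14,4]$, it follows that
\begin{equation}\label{cubic}
m(r)-m(t)\asymp\lambda\frac{r-t}t,\qquad Y(r,t)\asymp\lambda\frac{(r-t)^3}t,\qquad-\partial_tY(r,t)\asymp\lambda\frac{(r-t)^2}t.
\end{equation}
The zones below the label $m(2\sqrt s)$ are the $Z_j$ with $j\ge n$, and their total mass is at most $2\ell$. Let $m(r)$ be a regular label with $r\le2\sqrt s$. By Lemma~\ref{Jprop}(iii),
\begin{equation}\label{shift}
X(m(r),t)=P(t)+Y(r,t)+e(r),\qquad0\le e(r)\le\min\{\ell r^2,\ r^3+s^2\}.
\end{equation}
By \eqref{defect}, a particle with this label therefore satisfies, for $t\ge0$,
\begin{equation}\label{medium}
-\ell t^2\le y_p(t)-Y(r,t)\le\ell r^2,\qquad-2\ell t\le\dot y_p(t)-\partial_tY(r,t)\le0.
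\end{equation}

\begin{lemma}\label{force}
Let $t\in[\tilde s,\sqrt s]$ and $\ell^{3/10}\le\sigma\le\frac12$. If a particle satisfies $\pm y_p(t)\ge\sigma^3t^2$, then $\pm\ddot y_p(t)\ge\lambda^2\sigma$.
\end{lemma}

\begin{proof}
We have $\ddot y_p=g\,(M(x_p,t)-m(t))$. By \eqref{cubic} and \eqref{medium}, all regular labels $m(r)$ with $r\le(1+\sigma)t$ have $y\le(C\lambda\sigma^3+3\ell)t^2<\sigma^3t^2$. For the upper sign this gives $M(x_p,t)\ge m((1+\sigma)t)-2\ell\ge m(t)+c\lambda\sigma$.

For the lower sign, there is a regular label $m(r)$ with $(1-\sigma)t\le r\le(1-\sigma/2)t$, because these labels fill an interval longer than $2\ell$. It has $y>-\sigma^3t^2$, so $M(x_p,t)\le m(r)\le m(t)-c\lambda\sigma$ by \eqref{defect}.
\end{proof}

\begin{lemma}[Escape]\label{escape}
Let $t_0\in[\tilde s,2s]$, $y_p(t_0)\ge\delta t_0^2$, and $\dot y_p(t_0)\ge2\delta t_0$. Then $\dot y_p\ge0$ on $[t_0,\sqrt s]$, and $y_p\ge\lambda^5t^2$ on $[2t_0,\sqrt s]$.
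\end{lemma}

\begin{proof}
Put $w=\delta t^2+\lambda^4(t-t_0)^3/t$. Then $w=\sigma^3t^2$, where $\sigma^3=\delta+\lambda^4\kappa^3$ and $\kappa=1-t_0/t$, and
$$
\ddot w\le2\delta+6\lambda^4\kappa\le(2\delta^{2/3}+6\lambda^{8/3})\,\sigma\le\lambda^2\sigma/2.
$$
Since $\sigma/2\ge\ell^{7/24}/2\ge\ell^{3/10}$, Lemma~\ref{force} gives $\ddot y_p\ge\ddot w$ as long as $y_p\ge w/8$. By continuity, $y_p\ge w$ and $\dot y_p\ge\dot w$ on $[t_0,\sqrt s]$.
\end{proof}

\subsection{The particles coming from earlier zones}

We call a particle \emph{early} if $0<\alpha_p\le\alpha_{n+1}$. For these labels $|J(\cdot,0)|\le C\tilde s^2$ and $|\partial_tJ(\cdot,0)|\le C\tilde s$. Since $|\ddot y_p|\le1$, early particles satisfy
\begin{equation}\label{early}
|y_p(t)|\le C\max\{t,\tilde s\}^2,\qquad|\dot y_p(t)|\le C\max\{t,\tilde s\}.
\end{equation}
An early particle is \emph{fast} if $y_p(t_2)\ge2\delta t_2^2$, so that the fast particles have mass $\mu$. It is \emph{slow} if $y_p<-\ell^{1/2}t^2$ on $[t_2,\sqrt s]$. The remaining ones must hover near $y=0$ for a long time, and their own repulsion makes their mass negligible.

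\begin{lemma}\label{classes}
Fast particles satisfy $\dot y_p\ge0$ on $[t_2,\sqrt s]$ and $y_p\ge\lambda^5t^2$ on $[2t_2,\sqrt s]$. The set $\mathcal H$ of early particles that are neither fast nor slow has mass at most $\ell^4$.
\end{lemma}

\begin{proof}
\textit{Step 1. Localization.} By Lemma~\ref{force}, the functions $(y_p-\delta t^2)_+$ and $(-y_p-\ell^{1/2}t^2)_+$ are convex on $[\tilde s,\sqrt s]$. For an early particle, both are at most $C\tilde s^2<\delta t_1^2$ at $t=\tilde s$. If $y_p(t_0)\ge2\delta t_0^2$ for some $t_0\in[t_1,t_2]$, the first function thus has a positive derivative at $t_0$, and Lemma~\ref{escape} applies. This proves the claim on fast particles. It also shows that all other early particles satisfy $y_p<2\delta t^2$ on $[t_1,t_2/2]$.

For $p\in\mathcal H$, the second function vanishes at some time in $[t_2,\sqrt s]$, so it is at most $C\tilde s^2$ on $[\tilde s,t_2]$. Hence
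\begin{equation}\label{hover}
|y_p|\le2\ell^{1/2}t^2,\qquad|\dot y_p|\le C\ell^{1/4}t\qquad\text{on }[t_1,t_2/2],\quad p\in\mathcal H,
\end{equation}
where the second bound follows from the first and from $|\ddot y_p|\le1$ by interpolation.

\medskip\noindent\textit{Step 2. Two hovering particles are very close.} Let $p,q\in\mathcal H$, $z=|y_p-y_q|$, and $[t,2t]\subset[t_1,t_2/2]$. The labels $m(r)$ with $\frac43t\le r\le\frac53t$ are regular and have mass at least $c\lambda$. By \eqref{cubic} and \eqref{medium}, their particles lie to the right of $p$ and $q$ at time $t$, and to the left of both at time $2t$. While such a particle is between $p$ and $q$, we have $|Y(r,\cdot)|\le C\ell^{1/2}t^2$, hence $|\partial_tY(r,\cdot)|\le C\ell^{1/3}t$, and its speed relative to them is at most $C\ell^{1/4}t$. It therefore stays between them for a time at least $\min_{[t,2t]}z/(C\ell^{1/4}t)$. By \eqref{between} and the convexity of $z\ge0$,
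$$
\frac{c\lambda}{\ell^{1/4}t}\min_{[t,2t]}z\le\dot z(2t)-\dot z(t)\le\frac Ct\max_{[t/2,4t]}z.
$$
Using convexity again, we obtain, whenever $[t'/2,2t'']\subset[t_1,t_2/2]$,
$$
\max_{[t',t'']}z\le\max\Big\{\min_{[t'/2,t']}z,\ \min_{[t'',2t'']}z\Big\}\le\ell^{1/5}\max_{[t'/4,4t'']}z.
$$
Put $t_*=\tilde s^{2/3}$. We apply this inequality $25$ times, starting from $[t_*,3t_*]$, and then use \eqref{hover}. This gives $z\le C\ell^5t_*^2$ on $[t_*,3t_*]$.

\medskip\noindent\textit{Step 3. Conclusion.} By \eqref{triple}, the function $D(t)=\iint_{\mathcal H\times\mathcal H}|x_p-x_q|\,d\PP\,d\PP$ satisfies $\ddot D\ge\PP(\mathcal H)^3/6$ in distributions. Therefore
$$
\tfrac16\,\PP(\mathcal H)^3t_*^2\le D(t_*)-2D(2t_*)+D(3t_*)\le C\ell^5t_*^2\,\PP(\mathcal H)^2,
$$
and $\PP(\mathcal H)\le C\ell^5\le\ell^4$.
\end{proof}

We now estimate the impulse that the early particles give to the labels near $Z$. Put
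$$
s_-=(1-\lambda^2)s,\qquad s_+=(1+\ell^{1/5})s,\qquad\mathcal I=\big[\alpha_n-\ell,\ m((1+\lambda^2)s)\big].
$$
For particles with labels $\alpha_p<\alpha_q$ in $\mathcal I$, let $\eta=\alpha_q-\alpha_p$, $z=x_q-x_p$, and $\bar z=\int_{\alpha_p}^{\alpha_q}J\,d\alpha$. Let $Q(t)$ be the mass of the early particles with $x_p(t)<x(t)<x_q(t)$. By Lemma~\ref{regular}, $z-\bar z$ vanishes for $t\le0$, and
\begin{equation}\label{impulse}
\ddot z-\ddot{\bar z}=gQ\qquad\text{on }[0,s].
\end{equation}

\begin{lemma}[Impulse]\label{kick}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha_q\le\alpha_n$, then $\int_0^{s_-}Q\,dt\ge c\lambda^4\mu\eta s$.
\item If $\alpha_q\ge\alpha_n$ and $\mu\le\ell^{2.1}$, then $\int_0^{s_+}Q\,dt\le\ell^2(\eta+\ell)s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first locate the early particles, using \eqref{Tzone}, \eqref{cubic}, and \eqref{medium}. The left endpoint of $\mathcal I$ is regular. It has $y\ge c\lambda s^2$ on $[0,t_2]$, so by \eqref{early} all early particles lie to the left of $p$ up to time $t_2$. It also has $y\ge-C\ell^{3/5}t^2$ on $[0,s_+]$, so the slow particles lie to the left of $p$ up to time $s_+$. On $[s_-,s_+]$ the regular labels in $\mathcal I$ have $y\le C\lambda^7s^2$, so the fast particles lie to their right by Lemma~\ref{classes}.

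(i) Every fast particle passes from the left of $p$ to the right of $q$ during $[0,s_-]$. All the velocities involved are at most $Cs$, and $z\ge\bar z\ge c\lambda^4s^2\eta$ by Lemma~\ref{Jprop}(ii). The passage thus lasts at least $c\lambda^4\eta s$.

(ii) The function $\partial_tY(r,t)$ increases in $t$ for $t\le r$. On $[0,s_-]$, \eqref{defect} therefore gives
$$
\dot y_p\le\partial_tY(T(\alpha_p),s_-)+sk\ell\le-c\lambda^5s.
$$
A fast particle can lie between $p$ and $q$ only during $[t_2,s_-]$, and there $\dot y\ge0$ for it. So it stays between them for a time at most $C\max_{[0,s]}z/(\lambda^5s)$. Put $S=\int_0^{s_+}Q\,dt$. Since $J\le s^2$ on $\mathcal I\times[0,s]$, \eqref{impulse} gives $\max_{[0,s]}z\le\eta s^2+sS$. Adding the contribution of $\mathcal H$, we find
$$
S\le C\mu\lambda^{-5}(\eta s+S)+2\ell^4s,
$$
which implies the claim.
\end{proof}

\subsection{Proof of the alternation theorem}

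Let $o$ be a particle with the regular label $\alpha_n$.

\begin{proof}[Proof of Theorem~\ref{switch} for $\mu\ge\ell^{1.9}$]
By \eqref{impulse} and Lemma~\ref{kick}(i), every pair with labels in $\overline Z$ satisfies $z\ge\bar z$ and $\dot z\ge\dot{\bar z}+\kappa\eta$ at time $s_-$, where $\kappa=c\lambda^4\mu s$. The function $\tilde J=J+\kappa(t-s_-)$ is positive on $\overline Z\times[s_-,1]$. Indeed, $J>0$ for $t\le s$, and for $t\ge s$
$$
\tilde J\ge\big(c\lambda^6\ell^{1.9}-C\lambda^{-18}\ell^2\big)s^2>0.
$$
By Lemma~\ref{order}, the labels in $\overline Z$ remain ordered at all times. Hence the labels in $Z$ never pass a larger label.

Now let $t=\sqrt s$. Among the labels in $(0,\alpha_n)$, only those in the zones $Z_j$ with $j>n$ can lie to the right of $o$. Since $y_o(t)\le\ell s^2$, we get $\mu_n\le2\ell_{n+1}$.

The label $m(r)=m(t)-3\ell$ is regular, and $|r-t|\le C\ell t/\lambda$. For this label the probability in \eqref{defect} is at most $2\ell_{n+1}$ at all times. By \eqref{shift}, its particles satisfy
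$$
y(t)\ge Y(r,t)-\ell_{n+1}t^2\ge-\big(C\lambda^{-2}\ell^3+\ell^{3/2}\big)t^2>-\ell^{5/4}t^2.
$$
All larger labels lie further to the right. Thus $M\le m(t)-3\ell$ on the interval used to define $\Lambda_n$, and $\Lambda_n\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{switch} for $\mu\le\ell^{2.1}$]
Let $\alpha_p$ lie in the middle third of $Z$. We show that $p$ escapes. Write $t=s(1+\sigma)$ and put $w=x_p-x_o+Y(s,\cdot)$, so that
\begin{equation}\label{weq}
\ddot w=g\,\big(M(x_p,t)-M(x_o,t)+m(s)-m(t)\big).
\end{equation}

\medskip\noindent\textit{Step 1. Launch.} Put $\sigma_0=\ell\lambda^{-4}$, so that $k\ell=\sigma_0^2/\lambda$. On $[\alpha_p,\alpha_n]$ we have $J(\cdot,s)=J_0(\cdot,s)\le\frac12(s\ell/\lambda)^2+s^3$ and $\partial_tJ_0(\cdot,s)\le s\ell/\lambda$. Applying \eqref{impulse} and Lemma~\ref{kick}(ii) to the pair $(p,o)$ gives
$$
w(s)\ge-\sigma_0^3s^2,\qquad\dot w(s)\ge\big(k\ell-\ell^2/\lambda-2\ell^3\big)s\ge\frac{\sigma_0^2s}{2\lambda}.
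$$
All regular labels below $\alpha_n$ lie to the left of $p$, so $M(x_p,t)-M(x_o,t)\ge-2\ell$. Hence $\ddot w\ge-2\ell-\sigma\ge-2\sigma_0$ for $0\le\sigma\le\sigma_0$. At $\sigma=\sigma_0$ we obtain $w\ge\sigma_0^3s^2$ and $\dot w\ge3\sigma_0^2s$.

\medskip\noindent\textit{Step 2. Acceleration.} Fix a time with $\sigma_0\le\sigma\le\ell^{1/5}$. Let $q$ have the label $m(r)\in\mathcal I$, where $r=t+\lambda\sigma s$, and note that $m(r)-m(s)\le\sigma$. Apart from the intermediate labels, the mass between $o$ and $q$ consists of early particles and, after time $s$, of a mass at most $\ell$ from $Z$. By Lemma~\ref{kick}(ii) for the pair $(o,q)$,
$$
x_q(t)-x_o(t)+Y(s,t)\le Y(r,t)+r^3+2\ell^2(\sigma+\ell)s^2+\ell\sigma^2s^2\le C\lambda^4\sigma^3s^2,
$$
where we used \eqref{cubic} and $\ell\le\lambda^4\sigma$. If $w(t)\ge\frac12\lambda^3\sigma^3s^2$, it follows that $x_p(t)>x_q(t)$, and \eqref{weq} gives
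$$
\ddot w\ge\tfrac12\big(m(r)-m(t)\big)\ge c\lambda^2\sigma\ge6\lambda^3\sigma.
$$
By Step 1 and continuity, $w\ge\lambda^3\sigma^3s^2$ and $\dot w\ge3\lambda^3\sigma^2s$ for $\sigma_0\le\sigma\le\ell^{1/5}$. Since $y_p=w+y_o-Y(s,\cdot)$, \eqref{medium} yields
$$
y_p(s_+)\ge\lambda^3\ell^{3/5}s^2-\ell s_+^2\ge\delta s_+^2,\qquad
\dot y_p(s_+)\ge3\lambda^3\ell^{2/5}s-2\ell s_+\ge2\delta s_+.
$$
By Lemma~\ref{escape}, $y_p\ge\lambda^5t^2$ on $[4s,\sqrt s]$. Thus $\mu_n\ge\ell/3$.

\medskip\noindent\textit{Step 3. Effect on the density.} Let $t=\sqrt s$, and let $q$ have the regular label $m(t)$. During $[(1-\lambda^2)t,t]$ we have $y_q\le C\lambda^7t^2$, so the whole middle third of $Z$ lies to the right of $q$. By \eqref{defect} and \eqref{shift},
$$
y_q(t)\le2t^3-\tfrac1{12}\lambda^4\ell t^2<-2\ell^{5/4}t^2.
$$
All smaller regular labels and all negative labels lie further to the left. Thus $M\ge m(t)-2\ell$ on the interval used to define $\Lambda_n$, and $\Lambda_n\le2$.
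\end{proof}

\section{Failure of selection}\label{selection}

Fix a sequence $(\theta_j,\nu_j)$ as in Theorem~\ref{main}(iii), and put $\eps_j=\sqrt{\theta_j+\nu_j}$, which we may assume to be at most $1$. Let $\PP^{\ba,j}$ be the law of the solution of \eqref{MV} with datum $\ba$. We first prove that the later zones cannot influence the limiting emission of the earlier ones. The reason is that such an influence has size $e^{-c/\eps}$, whereas the dynamics amplifies it by at most $e^{C/\sqrt\eps}$.

\subsection{Locality}

\begin{proposition}[Locality]\label{locality}
Let $\ba,\ba'\in\mathcal K$ and $n,n'\ge1$ satisfy $a_{n+i}=a'_{n'+i}$ for all $i\ge1$. Suppose that $\PP^{\ba,j}\to\PP$ and $\PP^{\ba',j}\to\PP'$ along the same subsequence. Then $\mu_{n+1}(\PP)=\mu_{n'+1}(\PP')$.
\end{proposition}

\begin{proof}
We may assume that $s=s_n\le s'_{n'}$, and we keep the notation of Section~\ref{alternation}. Then $X=X'$ for $\alpha\le m(s/2)$. We construct the two solutions $x,x'$ of \eqref{MV} with the same $\alpha$ and $W$, and call a sample \emph{good} if it belongs to $\mathcal G$.

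\medskip\noindent\textit{Step 1. A curve that is crossed in one direction only.} Good paths satisfy $x-X(\alpha,\cdot)\to0$ in $C^1([-1,0])$, uniformly over the samples. Indeed, by \eqref{FM} and Lemma~\ref{regular}(i), every limit of good paths solves $\ddot x=gM(x,t)$ on $[-1,0]$, where $M$ is the field of the flow $X$. This field is Lipschitz in $x$, locally uniformly for $t<0$, so the limit is one of the curves $X(\alpha,\cdot)$. The same holds for $x'$.

Let $\beta$ be the affine function with $\beta(-1)=m(s/2)$ and $\beta(0)=m(s/4)$. Define
$$
\gamma(t)=X(\beta(t),t)\quad(-1\le t\le0),\qquad\gamma(t)=\gamma(0)-2Rt\quad(0\le t\le t_2).
$$
On $[-1,0]$, $X(\cdot,t)$ is strictly increasing and $\dot\gamma-\partial_tX(\beta,t)=J(\beta,t)\dot\beta<0$. On $[0,t_2]$, good paths have speed at most $R$. So, for large $j$, whenever a good path of either system meets $\gamma$, its velocity exceeds the one-sided derivatives of $\gamma$. A good path with $x(t)\le\gamma(t)$ therefore satisfies $x\le\gamma$ at all earlier times. In particular its label is at most $m(s/2)$, so $x$ and $x'$ have the same initial values.

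Moreover, $\gamma(0)-X(\alpha_{n+1},0)\ge c\lambda s^2$, while $t_2\le s^{5/2}$. For large $j$, all good paths with $\alpha\le\alpha_{n+1}$ thus satisfy $x(t_2)<\gamma(t_2)$.

\medskip\noindent\textit{Step 2. Stability to the left of the curve.} Let $D(t)$ be the supremum of $|x(r)-x'(r)|$ over all good samples and all times $r\le t$ with $\min\{x(r),x'(r)\}\le\gamma(r)$. If $z\le\gamma(t)$ lies between $x(t)$ and $x'(t)$ for a good sample, then $|x(t)-z|\le D(t)$. By Lemma~\ref{regularized},
$$
|M(z,t)-M'(z,t)|\le2LD(t)+\PP(\mathcal G^c)\qquad\text{for }z\le\gamma(t),
$$
where $M$ and $M'$ now refer to the two regularized solutions. We subtract the two equations \eqref{MV} and use Step 1, \eqref{FM}, and the Lipschitz bound on the fields. This gives
$$
D(t)\le\int_{-1}^t(t-r)\big(3LD(r)+Ce^{-c/\eps_j}\big)\,dr.
$$
Since $L=C/\eps_j$, we conclude that $D(t_2)\le C\exp(-c/\eps_j+C/\sqrt{\eps_j})\to0$.

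Hence the joint laws of the label and of $x(t_2)$ under $\PP$ and $\PP'$ agree on $\{0<\alpha\le\alpha_{n+1}\}$. The two masses in the statement are the measures of the same set under these laws.
\end{proof}

\subsection{Proof of the main theorem}

Let $\mathcal D$ be the set of Lemma~\ref{Jprop}, which we identify with $\mathcal K$. Part (i) of Theorem~\ref{main} follows from Lemmas~\ref{compactness}, \ref{Jprop}(ii), and~\ref{regular}(i).

The formula defining $\Lambda_n$ makes sense for every law on paths, and it is jointly continuous in $\ba$ and in the law. For $N\ge1$, let $U_N^\pm$ be the set of all $\ba\in\mathcal K$ for which there is $j\ge N$ with
\begin{equation}\label{parity}
\pm(-1)^n\Big(\Lambda_n(\PP^{\ba,j})-\frac52\Big)>\frac13\qquad\text{for }n=1,\dots,N.
\end{equation}

\begin{lemma}\label{dense}
The sets $U_N^+$ and $U_N^-$ are open and dense in $\mathcal K$.
\end{lemma}

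\begin{proof}
They are open by the continuous dependence in Lemma~\ref{regularized}. To prove density, let $\ba^*\in\mathcal K$ and $N'\ge N$, and put $d=a^*_{N'}$. Consider the four sequences that agree with $\ba^*$ up to the index $N'$, then pass from $d$ to either $8d$ or $28d/3$ in either four or five steps of equal ratio, and then continue with $14d\,(3/2)^i$, $i\ge0$. They belong to $\mathcal K$, because
$$
\Big(\frac32\Big)^5<8<\frac{28}3<\Big(\frac74\Big)^4,\qquad\frac{14}8=\frac74,\qquad\frac{14}{28/3}=\frac32.
$$
By Lemma~\ref{compactness}, their regularized solutions converge to admissible solutions along a common subsequence. By Proposition~\ref{locality}, the emitted mass attached to the zone with parameter $14d$ has the same value $\mu$ in the four limits.

If $\mu\le e^{-2.1\cdot8d}$, then the zone with parameter $8d$ fires, by Theorem~\ref{switch}. Otherwise $\mu>e^{-16.8\,d}>e^{-1.9\cdot28d/3}$, and the zone with parameter $28d/3$ is quenched. In either case we obtain two sequences such that $Z_{N'+4}$ in the first and $Z_{N'+5}$ in the second are in the same state. By Theorem~\ref{switch}, the zones with smaller indices alternate, with opposite parities in the two limits. For large $j$ in the subsequence, one sequence therefore satisfies \eqref{parity} with the upper sign and the other with the lower sign. Both agree with $\ba^*$ up to the arbitrary index $N'$.
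\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii) and (iii)]
Let $\ba\in\mathcal K$ and fix a sign. By Lemma~\ref{dense}, there are $\ba^N\in U_N^\pm$ with $\ba^N\to\ba$. Let $j_N\ge N$ be as in \eqref{parity}. By Lemma~\ref{compactness}, a subsequence of $\PP^{\ba^N,j_N}$ converges to an admissible solution $\PP^\pm$ with datum $\ba$, and
$$
\pm(-1)^n\Big(\Lambda_n(\PP^\pm)-\frac52\Big)\ge\frac13\qquad\text{for every }n\ge1.
$$
Hence the densities of $\PP^+$ and $\PP^-$ differ at each of the times $\sqrt{s_n}$, which decrease to $0$. The change of variables \eqref{lens} is the same for both solutions and maps $t=0$ to the time $T_*$ of \eqref{VP}. This proves (ii).

By Baire's theorem, $\bigcap_N(U_N^+\cap U_N^-)$ is a dense $G_\delta$ subset of $\mathcal K$. For $\ba$ in this set we may take $\ba^N=\ba$ for every $N$ and for both signs. Then $\PP^+$ and $\PP^-$ are subsequential limits of $\PP^{\ba,j}$, which proves (iii).
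\end{proof}

\begin{thebibliography}{99}

\bibitem{Ballard} P.~Ballard, The dynamics of discrete mechanical systems with perfect unilateral constraints, \emph{Arch. Ration. Mech. Anal.} 154 (2000), 199--274.

\bibitem{BGSW} Y.~Brenier, W.~Gangbo, G.~Savar\'e, and M.~Westdickenberg, Sticky particle dynamics with interactions, \emph{J. Math. Pures Appl.} 99 (2013), 577--617.

\bibitem{CCS} M.~Colombo, G.~Crippa, and M.~Sorella, Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence, \emph{Ann. PDE} 9 (2023), no.~21.

\bibitem{Dawson} J.~M.~Dawson, Nonlinear electron oscillations in a cold plasma, \emph{Phys. Rev.} 113 (1959), 383--387.

\bibitem{DMN} R.~De~la~cruz, R.~Mondal, and W.~Neves, Existence and uniqueness of entropy solutions for nonautonomous pressureless gas dynamics, arXiv preprint, 2026.

\bibitem{ELT} S.~Engelberg, H.~Liu, and E.~Tadmor, Critical thresholds in Euler--Poisson equations, \emph{Indiana Univ. Math. J.} 50 (2001), 109--157.

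\bibitem{GGS} L.~Galeati, F.~Giovagnini, and M.~Sorella, Non-selection of Lagrangian trajectories in the zero-noise limit for a class of stochastic regularizations, arXiv:2606.07096.

\bibitem{Hauray} M.~Hauray, Mean field limit for the one dimensional Vlasov--Poisson equation, \emph{S\'eminaire Laurent Schwartz} 2012--2013, Exp.~XXI.

\bibitem{HWX} F.~Huang, J.~Wu, and H.~Xiong, Sharp nonuniqueness for the three-dimensional Vlasov--Poisson system, arXiv:2612.09784.

\bibitem{HT} L.~Huysmans and E.~S.~Titi, Non-uniqueness and inadmissibility of the vanishing viscosity limit of the passive scalar transport equation, arXiv:2307.00809.

\bibitem{Iacobelli} M.~Iacobelli, Non-uniqueness for the forced one-dimensional Vlasov--Poisson equation, arXiv:2610.31629.

\bibitem{MMZ} A.~J.~Majda, G.~Majda, and Y.~Zheng, Concentrations in the one-dimensional Vlasov--Poisson equations I: Temporal development and non-unique weak solutions in the single component case, \emph{Physica D} 74 (1994), 268--300.

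\bibitem{GMajda} G.~Majda, A study of weak solutions and their regularizations by numerical methods, final report, grant AFOSR-91-0309, DTIC AD-A277453.

\bibitem{Niederer} U.~Niederer, The maximal kinematical invariance group of the harmonic oscillator, \emph{Helv. Phys. Acta} 46 (1973), 191--200.

\bibitem{Wei} D.~Wei, 1D Vlasov--Poisson equations with electron sheet initial data, \emph{Kinet. Relat. Models} 3 (2010), 729--754.

\bibitem{ZZM} P.~Zhang, Y.~Zheng, and N.~J.~Mauser, The limit from the Schr\"odinger--Poisson to the Vlasov--Poisson equations with general data in one dimension, \emph{Comm. Pure Appl. Math.} 55 (2002), 582--632.

\bibitem{ZM} Y.~Zheng and A.~Majda, Existence of global weak solutions to one-component Vlasov--Poisson and Fokker--Planck--Poisson systems in one space dimension with measures as initial data, \emph{Comm. Pure Appl. Math.} 47 (1994), 1365--1401.

\end{thebibliography}

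\end{document}
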